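# Conformal invariance and Onsager exponents in the 2d quasi-periodic Ising model at arbitrary disorder strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the square-lattice Ising ferromagnet with couplings modulated quasi-periodically in both directions stays in the Onsager universality class, however strong the modulation is. The coupling function is assumed positive, $C^1$ and compatible with the symmetries of the lattice, and the frequency is of bounded type. For every phase, the exponents of the correlation length, the magnetization and the critical spin correlation are $1$, $1/8$ and $1/4$. At criticality the crossing probabilities have conformally invariant limits and the FK interfaces converge to $\mathrm{SLE}_{16/3}$. No expansion in the disorder is used. A square-summability bound for influences and a uniqueness theorem for stationary fermionic zero modes allow us to replace the model, at each large scale, by a periodic one.

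## 1. Introduction

### 1.1. Universality and the Harris–Luck criterion at strong disorder

Harris [Ha] proposed to decide whether disorder changes a critical point by comparing the fluctuations of the couplings in a box with the critical window of that box. Luck [Lu] adapted the argument to aperiodic media. A smooth quasi-periodic modulation has very small fluctuations, so it should be irrelevant for the planar Ising model. Gallone and Mastropietro [GM] proved this for the energy correlations when the modulation is weak.

The criterion concerns linear stability and says nothing about large modulations. Other quasi-periodic systems, such as the almost Mathieu operator, change behavior at a finite strength of the disorder. For layered Ising models whose couplings may vanish, numerical work indicates a new universality class [CCL]. One may therefore ask whether a two-dimensional quasi-periodic ferromagnet leaves the Onsager class when the modulation is large. For the following family we show that it never does.

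### 1.2. Main result

Consider the nearest-neighbor Hamiltonian on $\mathbb Z^2$
$$-\sum_{e=xy}J_e\sigma_x\sigma_y ,$$
under the following assumptions.

1. If $m_e$ is the midpoint of $e$, then
$$J_e=J(\alpha+\omega m_e)\ \ (e\text{ horizontal}),\qquad J_e=\tilde J(\alpha+\omega m_e)\ \ (e\text{ vertical}).\tag{1.1}$$
Here $\tilde J(s,t)=J(t,s)$, and the phase $\alpha\in\mathbb T^2=\mathbb R^2/\mathbb Z^2$ is arbitrary.
2. $J\in C^1(\mathbb T^2)$ is strictly positive and even in each variable.
3. $\omega$ is of bounded type: $\inf_{k\ge1}k\operatorname{dist}(k\omega,\mathbb Z)>0$.

For example, $\omega$ may be any quadratic irrational. The function $J$ may be $1+\lambda\cos2\pi s\cos2\pi t$ with any $|\lambda|<1$, or $\exp(\lambda_1\cos2\pi s+\lambda_2\cos2\pi t)$ with any real $\lambda_1,\lambda_2$.

A *quad* $\Omega$ is a simply connected domain whose boundary is divided into four arcs. Two opposite arcs $E_1,E_2$ are its *ends*, and the other two are its *sides*. Map $\Omega$ conformally onto the unit disc so that the ends become antipodal arcs, and let $2\theta_*(\Omega)$ be their common length. On a lattice quad we identify all spins of $E_i$ with one spin $\sigma_{E_i}$ and leave the sides free. In infinite volume, $\langle\cdot\rangle$ is the plus state.

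**Theorem 1.1.** *Assume (1)–(3). There is $\beta_c\in(0,\infty)$, independent of $\alpha$, such that the following holds, uniformly in $\alpha$ and in the positions.*

1. *For $\beta<\beta_c$, all limit points of $-|x-y|^{-1}\log\langle\sigma_x\sigma_y\rangle$ as $|x-y|\to\infty$ are positive. As $\beta\uparrow\beta_c$ they equal $(\beta_c-\beta)^{1+o(1)}$.*
2. *For $\beta>\beta_c$ we have $\langle\sigma_x\rangle>0$, and $\langle\sigma_x\rangle=(\beta-\beta_c)^{1/8+o(1)}$ as $\beta\downarrow\beta_c$.*
3. *At $\beta_c$ we have $\langle\sigma_x\sigma_y\rangle=|x-y|^{-1/4+o(1)}$.*
4. *At $\beta_c$, if uniformly bounded lattice quads of vanishing mesh converge to $\Omega$ in the Carathéodory sense, then*
$$\langle\sigma_{E_1}\sigma_{E_2}\rangle\to\tan\big(\theta_*(\Omega)/2\big).$$
*In domains with one wired and one free arc that converge in the same sense, the uniformized FK interface converges in law to chordal $\mathrm{SLE}_{16/3}$.*

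**Remark 1.2.**

1. The ratio $\max J/\min J$ is arbitrary. The model need not be self-dual, and no formula for $\beta_c$ is used.
2. The theorem does not contain [GM]. For weak disorder that paper allows all Diophantine frequencies, assumes no symmetry, and gives asymptotics of the energy correlations with no logarithmic corrections. Our exponents are determined up to $o(1)$.

### 1.3. Sketch of the proof

The influence of an edge on a crossing probability is the determinant of two solutions of the lattice Dirac equation. An area identity shows that the squares of the influences have bounded sum (Section 2). A change of the phase of order $1/r$ therefore has at most a bounded effect at scale $r$. This is exactly the borderline case, since replacing $\omega$ by a convergent $p/q$ with $q\asymp r$ is a change of this order.

Section 3 improves "bounded" to "vanishing". Seen from a random point, the two solutions converge to stationary ones. A count of sign changes shows that stationary pairs with positive determinant are unique up to a constant matrix. Hence, to leading order, a shift of the phase acts as a fixed multiple of a uniform change of the couplings. Periodicity in the phase forces its effect to vanish.

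It remains to treat periodic models with bounds independent of the period (Section 4). Together the two steps show that, at large scales, the model is either close to the conformally invariant one or leaves criticality for good. This locates $\beta_c$ and identifies the scaling limit (Section 5). The exponents follow in Section 6.

### 1.4. Comparison with previous results

For the homogeneous model and for isoradial graphs, item 4 is due to Smirnov, to Chelkak and Smirnov, and to their collaborators [Sm, CS, CDHKS]. This covers some quasi-periodic tilings, but only with special integrable couplings. Chelkak [Ch] introduced s-embeddings and treated each fixed critical periodic model. See [Ma1, Pa, CW] for extensions. These results assume an embedding with good geometry, which is not known for (1.1). Mahfouf [Ma2] deforms embeddings to treat random perturbations that vanish with the mesh, and the preprint [OA] concerns sufficiently weak independent disorder. We know of no earlier result for (1.1) at large modulation, apart from integrable cases.

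We use the fermions of Kadanoff and Ceva, Smirnov's function $H$, and the geometry of [Ch]. Lemma 2.2 is a form of Park's comparison principle [Ch, Proposition 2.11]. The count in Lemma 3.1 is in the spirit of Burton and Keane [BK]. Lemma 4.1 follows the oscillation theory of Gantmacher and Krein [GK], and Lemma 6.1 adapts Ahlfors' distortion argument. The use of the conformal radius in Lemma 6.3 goes back to [LSW]. The two substantial results that we quote are a Hölder estimate from [CLR, Ch] and the precompactness theorem of [KS].

## 2. Fermionic representation

We use the standard properties of the FK representation [Gr] freely. Fix $I=[\beta_1,\beta_2]$ so that crossing probabilities of large squares tend to $0$ at $\beta_1$ and to $1$ at $\beta_2$, uniformly over couplings in $[\min J,\max J]$. This is possible by comparison with Bernoulli percolation. We always take $\beta\in I$ and put
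$$\tan(\theta_e/2)=\tanh\beta J_e .$$
Then $\theta_e\in[\theta_0,\pi/2-\theta_0]$ for some $\theta_0>0$. Constants may depend on $J$ and $\omega$.

### 2.1. Solutions and influences

Each edge $e$ is a diagonal of a square *tile*, whose other diagonal is the dual edge. The segments bounding a tile are called *corners*. Each joins a primal vertex to a dual vertex. In every tile we give the sign $-1$ to the pair of left corners and $+1$ to the other pairs of consecutive corners. The product of the signs around any tile or vertex is then $-1$. Values at different corners are compared after *transport*, that is, multiplication by the signs along the way.

List the corners of a tile counterclockwise, with the first two meeting at a primal vertex. A real function $X$ on corners is a *solution* if in each tile its transported values have the form
$$(X_1,X_2,X_3,X_4)=\rho\big(\cos\varphi,\ \cos(\varphi+\theta_e),\ -\sin\varphi,\ -\sin(\varphi+\theta_e)\big).\tag{2.1}$$
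This is the propagation equation of [Ch]. Since $(X_2,X_4)$ is a rotation of $(X_1,X_3)$, two solutions define a function on vertices, up to a constant, by
$$H_{XY}(v)-H_{XY}(v^*)=X(c)Y(c),\qquad c=(v,v^*),\ v\text{ primal}.$$
Write $H_X=H_{XX}$. For a pair $\Psi=(X,Y)$ put
$$\Delta_e(\Psi)=X_3Y_1-X_1Y_3,\qquad |\Psi|_e^2=X_1^2+X_3^2+Y_1^2+Y_3^2\ge2|\Delta_e(\Psi)|,$$
$$S=H_X-H_Y+2iH_{XY},\qquad Q=H_X+H_Y .$$
A computation of its diagonals shows that the image of the tile under $S$ has signed area
$$\sin\theta_e\cos\theta_e\,|\Psi|_e^2\,\Delta_e(\Psi).\tag{2.2}$$

A *domain* is a finite set of tiles glued along some of their common corners into a closed disc. Its boundary may touch itself in the plane. A lattice quad $D$ is a domain with four marked boundary corners. They separate arcs $S_0,E_1,S_1,E_2$, listed counterclockwise. The ends $E_i$ start and stop at primal vertices, and the sides $S_i$ at dual vertices. Define the *angle* $\theta(D)\in(0,\pi/2)$ by
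$$\tan(\theta(D)/2)=\langle\sigma_{E_1}\sigma_{E_2}\rangle=\mathbb P_D(E_1\leftrightarrow E_2).$$
Duality exchanges ends and sides, replaces all angles by their complements, and replaces $H$ by $-H$.

A solution is *closed* at every interior vertex. It is called closed at a boundary vertex if its values at the two boundary corners there are opposite after transport through the domain.

**Lemma 2.1.** *Let $D$ be a quad.*

(a) *For all $\rho,\varphi$ there is a solution $Y$ that is closed except at the primal vertices of the ends and the dual vertices of the sides, and whose values at the marked corners are given by (2.1) with angle $\theta(D)$. These values are transported along the boundary, starting between $S_0$ and $E_1$, with an extra sign at each closed vertex.*

(b) *Let $\Psi_D$ be the pair of such solutions with $(Y_1,Y_3)=(0,1)$ and $(1,0)$. Then*
$$\Delta_e:=\Delta_e(\Psi_D)=\frac{\partial\theta(D)}{\partial\theta_e}\ge0,\qquad\sum_e\sin2\theta_e\,\Delta_e^2\le1.\tag{2.3}$$

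(c) *For adjacent tiles $e,e'$ at distance at least $3$ from the boundary, $\Delta_e\ge c\Delta_{e'}$.*

*Proof.* (a) The Kadanoff–Ceva correlators $\langle\sigma_v\mu_{v^*}\sigma_{E_i}\mu_{S_0}\rangle$, $i=1,2$, are solutions and are closed at the required vertices [Ch, Section 2]. Along each side they equal $\langle\sigma_v\sigma_{E_i}\rangle$ up to a constant sign. This sign is kept when the disorder passes $E_i$, and reversed when it passes the other end. With $t=\tan(\theta(D)/2)$, their marked values are thus $(1,1,t,-t)$ and $(-t,t,1,1)$. These span the vectors (2.1).

(b) Write $\Psi_D=(X,Y)$, and let $Y'$ be the second solution after $\theta_e$ is increased by $\varepsilon$. The increments defining $H_{XY'}$ sum to zero around every tile but $e$. Around $e$ they sum to $\varepsilon\Delta_e+o(\varepsilon)$. Along $\partial D$ only the marked corners contribute, and the same computation gives the increment of $\theta(D)$ plus $o(\varepsilon)$. This proves the identity. Positivity is Griffiths' inequality.

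Up to segments traversed back and forth, $S(\partial D)$ is a rhombus of side $1$ and area $\sin2\theta(D)$. This area is the sum of the areas (2.2), which gives the inequality.

(c) Let $A=\{E_1\leftrightarrow E_2\}$, and let $n_e$ indicate that $e$ is open. Up to a factor independent of $e$, we have $\Delta_e\asymp\operatorname{Cov}(1_A,n_e)$. The FKG inequality, conditionally on $n_{e'}$, gives
$$\operatorname{Cov}(1_A,n_e)\ge\operatorname{Cov}(1_A,n_{e'})\operatorname{Cov}(n_e,n_{e'})/\operatorname{Var}n_{e'}.$$
By FKG again, $\operatorname{Cov}(n_e,n_{e'})$ is at least the mean conditional covariance given all other edges. That covariance is nonnegative. It is at least $c$ when the other two edges at the common vertex are closed and the other two edges of the common face are open. This event has probability at least $c$. ∎

For $Y$ as in (a), $H_Y$ takes the values $0,\ Y_1^2,\ Y_1^2-Y_2^2,\ Y_4^2$ at the exceptional vertices of $S_0,E_1,S_1,E_2$. We call these the *levels* of the arcs.

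### 2.2. Ridges and crossings

Let $v$ be the primal vertex where the first two corners of a tile meet, and let $v'$ be the opposite vertex. By (2.1),
$$H_X(v')-H_X(v)=\cot^2\theta_e\,(X_1^2+X_2^2)-\frac{2\cos\theta_e}{\sin^2\theta_e}X_1X_2.\tag{2.4}$$
We say that $X$ *changes sign* at $v$ in this tile if $X_1X_2\le0$ and $(X_1,X_2)\ne0$. In that case $H_X(v')>H_X(v)$. Moreover, both dual vertices of the tile satisfy $H_X\ge H_X(v)-C(H_X(v')-H_X(v))$.

If $X$ is closed at $v$ and not identically zero around $v$, it changes sign there in some tile. We can therefore climb from one primal vertex to the next, after first moving along corners where $X$ vanishes if necessary. From any vertex $w$ this gives an *ascending path* of corners, which ends where $X$ is not closed. As long as the path uses tiles on which $H_X\le M$, it satisfies
$$H_X\ge H_X(w)-C\,(M-H_X(w)).\tag{2.5}$$
Dually, there are descending paths through dual vertices. In particular $H_X$ obeys the maximum and minimum principles.

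**Lemma 2.2.** *On a domain, suppose that $H_X\le H_Y$ at the primal vertices where $X$ is not closed and at the dual vertices where $Y$ is not closed, and that such vertices exist. Then $H_X\le H_Y$ everywhere.*

*Proof.* We show that $H_X-H_Y$ attains its maximum at one of these vertices. Multiplying $Y$ by a generic number close to $1$, we may assume that $|X(c)|=|Y(c)|$ only where both vanish.

Let the maximum be attained at a primal vertex $v$ where $X$ is closed. Then $|X|\ge|Y|$ around $v$. If $X$ changed sign at $v$, formula (2.4) would give a larger value of $H_X-H_Y$ at $v'$. Hence $X=Y=0$ around $v$, and the maximum is also attained at all its neighbors. The same holds at dual vertices where $Y$ is closed. Connectedness finishes the proof. ∎

For $0<s<\min(A,B)$ put
$$\Theta(s,A,B)=\arctan\sqrt{\tfrac B{A-s}}-\arctan\sqrt{\tfrac{B-s}A}.$$
This function is symmetric in $A,B$, and tends to $\pi/2$ as $s/A,\,s/B\to1$.

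**Lemma 2.3.** *Let $X$ be a solution on a quad $D$, with $H_X$ at most $0,A,s,B$ on $S_0,E_1,S_1,E_2$ respectively. The bound is not required at primal vertices of the sides where $X$ is closed. If $H_X>s$ on a path of corners joining the ends, then $\theta(D)\ge\Theta(s,A,B)$.*

*Proof.* Suppose not, and increase $A,B$ until $\theta(D)=\Theta(s,A,B)$. Take $Y$ from Lemma 2.1 with $\rho^2=A+B-s$ and $\tan\varphi=\sqrt{(B-s)/A}$. Its levels are $0,A,s,B$. At primal vertices of a side, $H_Y$ is at least the level of that side. Lemma 2.2 therefore gives $H_X\le H_Y$.

Since $Y_2Y_3<0$, the solution $Y$ changes sign at some dual vertex of $S_1$. Descend from there along dual edges. As $H_Y$ strictly decreases, the descent can only end on $S_0$. It meets the given path at a vertex, where $s<H_X\le H_Y\le s$. This is a contradiction. ∎

The lemma is asymptotically sharp in the following form.

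**Corollary 2.4.** *Let $-\theta<\varphi<0$, $A=\cos^2\varphi$, $B=\sin^2(\theta+\varphi)$, and let $\varepsilon>0$ be small. Suppose that on the four arcs of $D$ the function $H_X-\varepsilon$ is at most $0,\ A,\ B-\sin^2\varphi,\ B$. Suppose also that $H_X>B-\varepsilon$ on a path joining the ends. Then $\theta(D)\ge\Theta(B-2\varepsilon,A,B)$. This bound tends to $\theta$ as $\varepsilon\to0$ and then $\varphi\to0$.*

## 3. Elimination of the phase

### 3.1. Stationary zero modes

Fix $\beta$. A *stationary pair* is a random $(\alpha,\Psi)$, where $\Psi$ is a pair of solutions on the whole plane for the phase $\alpha$. We require that $\Delta_e(\Psi)$ be positive and integrable for every $e$, and that the law be invariant under
$$(\alpha,\Psi)\mapsto(\alpha+\omega x,\Psi(x+\cdot)),\qquad x\in\mathbb Z^2.$$
Let $e_1,e_2$ be the edges leaving the origin in the positive directions.

**Lemma 3.1.** *There is $g=g(\beta)\in\mathbb R^2$ such that every stationary pair satisfies*
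$$\mathbb E\sum_{e=e_1,e_2}\Delta_e(\Psi)\,(\nabla_\alpha\theta_e-g)=0.\tag{3.1}$$

*Proof.* For an ergodic pair, (3.1) defines a vector $g$. By ergodic decomposition it suffices to show that two ergodic pairs give the same vector. In both, $\alpha$ is uniform on $\mathbb T^2$. Couple them with the same $\alpha$, and with $\Psi,\Psi'$ conditionally independent given $\alpha$. The coupling is stationary.

For $k\in\mathbb R^4$ let $X^k$ be the corresponding combination of the four solutions. Since $\Psi$ vanishes at no corner, for almost every $k$ the solution $X^k$ is almost surely nowhere zero. By (2.1) it then has exactly one sign change in each tile. It also has an odd number of sign changes at each vertex. There are two tiles and two vertices per unit cell. Taking expectations, we find that each vertex has exactly one sign change. By Fubini's theorem, almost surely no open set of $k$ produces three sign changes at a vertex.

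Restrict the four solutions to the corners around a vertex. We claim that their span has dimension two. Otherwise it contains a hyperplane $w^\perp\subset\mathbb R^4$ that contains both components of $\Psi$. As $\Psi$ vanishes at no corner, $w$ has two nonzero entries $w_i,w_j$. In a sign pattern with three changes, the relative sign at $i,j$ can be prescribed by choosing the position of the missing change. Choose it so that the terms $i$ and $j$ of the scalar product with $w$ have opposite signs. Then $w^\perp$ contains a vector with this strict sign pattern, which we have excluded.

So $\Psi'=\Psi U$ around each vertex, for some matrix $U$. Since $\Delta_e(\Psi)\neq0$, this matrix is determined by any tile at the vertex. Hence $U$ is constant, and $\Delta_e(\Psi')=\det U\cdot\Delta_e(\Psi)$ for all $e$. The ratios $\sum\Delta_e\nabla_\alpha\theta_e/\sum\Delta_e$ over large boxes therefore agree for the two pairs. The ergodic theorem concludes the proof. ∎

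### 3.2. Slowly varying phases

For a Jordan quad $\Omega$, let $\Omega^r$ denote lattice quads whose marked boundaries, divided by $r$, converge uniformly to that of $\Omega$ as $r\to\infty$. For an affine map $h:\mathbb R^2\to\mathbb R^2$, let $F_r(\alpha,h)$ be the angle of $\Omega^r$ when $\alpha$ is replaced by $\alpha+r^{-1}h(m_e/r)$ in (1.1).

**Lemma 3.2.** *Let $\Omega$ be polygonal and let $\mathcal H$ be a bounded set of affine maps. Uniformly in $\beta\in I$,*
$$\int_{\mathbb T^2}\sup_{h\in\mathcal H}|F_r(\alpha,h)-F_r(\alpha,0)|\,d\alpha\to0 .$$

*Proof.* By (2.3) and the Cauchy–Schwarz inequality,
$$\sum_e\Delta_e\le Cr.\tag{3.2}$$
So $F_r$ is uniformly Lipschitz in $h$, and we may fix $h$. Passing to a subsequence, we may assume that $\beta$ converges. Let $g$ be the vector of Lemma 3.1 for the limit. Consider the model perturbed by $th$. We claim that, for every continuous $\chi$,
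$$\frac1r\sum_e\chi(m_e/r)\,\Delta_e\,(\nabla_\alpha\theta_e-g)\to0,\quad\text{uniformly in }\alpha\text{ and }t\in[0,1].\tag{3.3}$$

Take arbitrary sequences of $\alpha$ and $t$. Extend $\Psi_{\Omega^r}$ by zero, and choose $x$ uniformly in a box of side $Cr$ containing $\Omega^r$. Record $x/r$, the phase $\alpha+\omega x$, the pair $\Psi=\sqrt r\,\Psi_{\Omega^r}(x+\cdot)$, and the numbers $r\Delta_{x+e}$. Take a subsequential limit in law, allowing infinite values of $\Psi$.

The limit is stationary, and its first coordinate is invariant under shifts. By (2.3), $r\Delta_{x+e}$ is bounded in $L^2$. The distance from $x$ to $\partial\Omega^r$ diverges in probability. By Lemma 2.1(c), the limiting determinants are therefore either all zero or all positive. The area identity bounds the mean of $|\Psi|_e^2\Delta_e(\Psi)$. Thus, on the second event, $\Psi$ is finite and solves (2.1) for the limiting phase. Conditionally on this invariant event and on the first coordinate, we have a stationary pair. Lemma 3.1 and uniform integrability give (3.3).

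Put $T_r=r^{-1}\sum_e\Delta_e\ge0$. With $\chi=1$, (3.3) reads
$$r^{-1}\nabla_\alpha F_r(\alpha,th)=gT_r+o(1).$$
The left side has zero integral over $\mathbb T^2$. Hence $|g|\int T_r\,d\alpha\to0$, uniformly in $t$. Taking for $\chi$ the components of $h$, we also get
$$|\partial_tF_r(\alpha,th)|\le C|g|T_r+o(1).$$
Now integrate over $\alpha$ and $t$. ∎

Write $\Omega'\prec\Omega$ if a homeomorphism of the plane sends $\Omega$ to $[0,1]^2$ and $\Omega'$ to $[-\eta,1+\eta]\times[\eta,1-\eta]$, with vertical ends and $\eta>0$. By monotonicity, $\theta(\Omega'^r)\le\theta(\Omega^r)$ for large $r$. This remains true after a translation by a small multiple of $r$. Every Jordan quad can be approximated from both sides in this order by polygonal ones, with convergence of $\theta_*$.

Let $\theta_\alpha$ refer to the model (1.1). Let $\theta_{p/q}$ refer to the model with phase $0$ and with $\omega$ replaced by a convergent $p/q$.

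**Lemma 3.3.** *Let $\Omega'\prec\Omega$. There is $N_0$ such that, for every $N_1$,*
$$\theta_\alpha(\Omega^r)\ge\theta_{p/q}(\Omega'^r)-o(1),\qquad\theta_{p/q}(\Omega^r)\ge\theta_\alpha(\Omega'^r)-o(1)$$
*as $r\to\infty$, uniformly in $\alpha$, $\beta$ and $N_0\le r/q\le N_1$.*

*Proof.* Choose a polygonal $\Omega''$ with $\Omega'\prec\Omega''\prec\Omega$, and a small $\varepsilon$. Consider the phases within distance $\varepsilon/r$ of some $\alpha+\omega x$, where $x\in\mathbb Z^2$ and $|x|\le\varepsilon r$. By assumption (3) they have measure at least $c\varepsilon^4$. By Lemma 3.2 for $\Omega''$, one of them, $\alpha'$, makes the supremum in that lemma $o(1)$. Translation and (3.2) give
$$\theta_\alpha(\Omega'^r)-C\varepsilon\le\theta_{\alpha'}(\Omega''^r)\le\theta_\alpha(\Omega^r)+C\varepsilon.$$

Choose $y\in\mathbb Z^2\cap[0,q)^2$ with $|py/q-\alpha'|\le2/q$ on $\mathbb T^2$. Since $|\omega-p/q|\le q^{-2}$, we can write
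$$\tfrac pq(y+m_e)=\alpha'+\omega m_e+r^{-1}h(m_e/r),$$
with $h$ in a bounded set that depends only on $N_1$. Hence $\theta_{\alpha'}(\Omega''^r)=\theta_{p/q}(\Omega''^r+y)+o(1)$. Finally, $|y|\le2r/N_0$, so monotonicity applies when $N_0$ is large. ∎

## 4. Periodic approximants

For $q\ge2$, let $\mathcal P_q$ be the convex set of angle configurations in $[\theta_0,\pi/2-\theta_0]$ that are invariant under $q\mathbb Z^2$ and under the lattice symmetries fixing the origin. The approximants belong to it by assumptions (1) and (2). All estimates in this section are uniform in $q$. We identify $\mathbb R^2$ with $\mathbb C$.

### 4.1. The central pair

The corners form a square lattice with $2q$ rows and $2q$ columns per period. Equation (2.1) says that the right values of a tile are obtained from its left values by the matrix
$$\begin{pmatrix}\cosh\kappa_e&\sinh\kappa_e\\ \sinh\kappa_e&\cosh\kappa_e\end{pmatrix},\qquad \sinh\kappa_e=\begin{cases}\tan\theta_e&e\text{ vertical},\\ \cot\theta_e&e\text{ horizontal}.\end{cases}\tag{4.1}$$
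Put $\mathsf T_1X=X(\cdot+q)$ and $\mathsf T_2X=(-1)^qX(\cdot+iq)$.

When $\theta_e\equiv\pi/4$, the real and imaginary parts of a suitable branch of $\sqrt{v-v^*}$ are solutions. They are fixed by $\mathsf T_1,\mathsf T_2$ and give $S(z)=z$. The reflections $x\mapsto-x$ and $y\mapsto-y$ act on solutions by signed permutations $\mathsf R_1,\mathsf R_2$, independent of the angles. We choose their global signs so that $\mathsf R_1$ exchanges these two solutions and $\mathsf R_2$ fixes the first. Then $\mathsf R_1,\mathsf R_2$ are anticommuting involutions. Each $\mathsf R_j$ inverts $\mathsf T_j$ and commutes with the other translation. Indeed these relations hold up to sign, and the signs can be read on the two solutions.

**Lemma 4.1.** *Each model in $\mathcal P_q$ has a pair $\Psi=(\psi_+,\psi_-)$ with $\Delta_e(\Psi)>0$ for all $e$, and a number $m\in\mathbb R$, such that*
$$\mathsf T_1\psi_\pm=e^{\pm m}\psi_\pm,\quad\mathsf T_2\psi_\pm=\psi_\pm,\quad\mathsf R_2\psi_\pm=\pm\psi_\pm,\quad\mathsf R_1\psi_+=\psi_-.$$
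*The number $m$, and the pair up to a scalar, depend continuously on the model. For constant angles, $m$ changes sign exactly at $\pi/4$.*

*Proof.* A solution with $\mathsf T_2X=X$ is determined by its $2q$ values on a column. On this space $\mathsf T_1$ is a product of matrices $e^{A}$. Each $A$ has nonnegative entries between consecutive indices, except that the entries between $2q$ and $1$ carry the sign $(-1)^q$. In the $k$-th exterior power these entries acquire the further sign $(-1)^{k-1}$. For $k=q\pm1$, the matrix $\Lambda^k\mathsf T_1$ is therefore nonnegative. It is primitive, because its diagonal is positive and all moves between consecutive indices occur.

Order the eigenvalues by decreasing modulus. Perron's theorem gives $|\lambda_{q-1}|>|\lambda_q|$ and $|\lambda_{q+1}|>|\lambda_{q+2}|$. It also gives positive Plücker coordinates $P$ for the leading invariant subspace of dimension $q+1$, and $P'$ for the leading left invariant subspace of dimension $q-1$.

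The spectral plane $V$ of $\lambda_q,\lambda_{q+1}$ is the part of the first subspace annihilated by the second. By the Cauchy–Binet formula, the first two coordinates are independent on $V$, because
$$\sum_{K\subset\{3,\dots,2q\},\ |K|=q-1}P_{\{1,2\}\cup K}\,P'_K>0 .$$
Any tile can be placed at the first two coordinates. So a basis of $V$ has $\Delta_e\ne0$ for all $e$.

The plane $V$ depends continuously on the model. The spectrum is invariant under inversion, so $V$ is preserved by the reflections. At $\theta_e\equiv\pi/4$ it is spanned by the two solutions above. Let $\psi_+$ span the line in $V$ fixed by $\mathsf R_2$, and put $\psi_-=\mathsf R_1\psi_+$. The relations follow. The eigenvalues and the $\Delta_e$ are positive by continuity.

For constant angles, $V$ consists of the solutions that change sign under a unit vertical shift. By (4.1) its eigenvectors on a column do not depend on the angle, and $m=\pm q(\kappa_{\rm vert}-\kappa_{\rm hor})$ with a fixed sign. ∎

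Let $H_\pm=H_{\psi_\pm}$ and $H_0=H_{\psi_+\psi_-}$ vanish at the origin. On a tile of the horizontal axis, $\psi_\pm$ have $|X_1|=|X_2|\ne0$. By (2.4), the increment of $H_\pm$ along the edge has modulus comparable to $X_1^2$. By continuity, $H_+$ increases and $H_-$ decreases along this axis. The same holds for $H_{\psi_+\pm\psi_-}$ on the vertical axis. Normalize $2H_0(iq)=1$, and put $a=2H_+(q)>0$.

The symmetries show that $H_\pm$ has period $iq$, that $H_0$ has period $q$, and that
$$H_0(z+iq)=H_0(z)+\tfrac12,\qquad H_+(z+q)=e^{2m}H_+(z)+\tfrac a2,\qquad H_-(z)=H_+(-\bar z).\tag{4.2}$$
Suppose that $|m|\le1$ and that $a$ is bounded. The monotonicity just shown bounds all three functions on the tiles along the boundary of the cell $[0,q]^2$. The maximum principle for $\psi_+$, $\psi_-$ and $\psi_++\psi_-$ bounds them inside. On the translate of the cell by $q(k_1+ik_2)$, with $|mk|\le1$, we obtain
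$$S=ak_1+ik_2+O(1+|m||k|^2),\qquad Q=O(1+|m||k|^2).\tag{4.3}$$

### 4.2. Polynomial solutions

We recall some facts from [Ch, Section 2]. If $\Delta_e(\Psi)>0$, then $S$ sends the tile to a positively oriented tangential quadrilateral, on which $Q$ has a $1$-Lipschitz extension. When these quadrilaterals do not overlap, $S$ is a *proper s-embedding*. On each tile any solution can be written as $X=u_1\psi_++u_2\psi_-$. Up to a constant factor, $f=u_1-iu_2$ is the associated s-holomorphic function. The definitions give
$$2\,dH_X=\operatorname{Re}(f^2dS)+|f|^2dQ,\qquad2\,d(H_{X\psi_+}+iH_{X\psi_-})=f\,dS+\bar f\,dQ .\tag{4.4}$$

**Hölder estimate** ([Ch, Theorem 2.18], [CLR, Proposition 6.13]). *Let a proper s-embedding cover a ball $B_R$. Suppose that $|Q(z)-Q(z')|\le\frac12|z-z'|$ whenever $|z-z'|\ge\delta$. Then every s-holomorphic $f$ satisfies $\operatorname{osc}_{B_r}f\le C(r/R)^\gamma\operatorname{osc}_{B_R}f$ for $C\delta\le r<R$, with absolute constants $C,\gamma>0$.*

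**Lemma 4.2.** *Take a sequence of models in $\bigcup_q\mathcal P_q$ and numbers $N\to\infty$, with $mN\to0$ and $a\to a_\infty\in(0,\infty)$. Put $\zeta=a_\infty x+iy$ for $z=x+iy$. For every polynomial $f$ there are solutions $X$ such that, locally uniformly,*
$$\tfrac2NH_X(Nqz)\to\operatorname{Re}\int_0^\zeta f^2 .$$

*Proof.* By (4.3), $S(Nqz)/N\to\zeta$ and $Q(Nqz)/N\to0$. All tiles are positively oriented, and the image of the boundary of a large box winds once. Hence $S$ is a proper embedding over balls of radius $O(N)$. On every fixed ball, the Hölder estimate eventually applies with a $\delta$ independent of the ball.

If s-holomorphic functions converge locally uniformly at scale $N$ to a continuous limit, the terms with $dQ$ in (4.4) tend weakly to zero. The limit is then holomorphic in $\zeta$, and $H_X$ converges as stated. It remains to produce all polynomials as such limits.

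Impose $\mathsf T_2X=(1+t/N)X$. For small $t$, the isolated spectral plane $V$ has an analytic continuation, with a basis $\Psi_t$. Normalize $\Psi_t=\Psi$ on one tile $e_0$ at the origin. Define matrices $U_j$, depending on the tile, and $M_j$ by
$$\Psi_t=\Psi\sum_jt^jU_j,\qquad \mathsf T_1\Psi_t=\Psi_t\sum_jt^jM_j .$$
Then $U_0=1$, $M_0=\operatorname{diag}(e^m,e^{-m})$, and for $j\ge1$
$$U_j(e_0)=0,\quad U_j(\cdot+iq)=U_j+\tfrac1NU_{j-1},\quad M_0U_j(\cdot+q)=\sum_{l=0}^jU_{j-l}M_l.\tag{4.5}$$

We prove by induction on $j\ge1$ that $NM_j$ is bounded and $U_j(Nqz)$ converges. Put $\lambda=1+N|M_j|$, and let $d$ be the maximum of $|U_j|$ on the cell $[0,q]^2$. By (4.5), $|U_j|\le C(d+\lambda K/N)$ within $K$ periods of the origin. The Hölder estimate gives
$$d\le CK^{-\gamma}(d+\lambda K/N).$$
For a fixed large $K$ this yields $d\le C\lambda/N$.

Summing (4.5), we see that $U_j(Nqz)/\lambda$ converges locally uniformly along a subsequence. The partial derivatives of the limit are
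$$\partial_y=\lim U_{j-1}/\lambda,\qquad\partial_x=\lim\sum_{l\ge1}U_{j-l}NM_l/\lambda.$$
If $\lambda\to\infty$, the first vanishes and the second does not. This contradicts holomorphicity, so $\lambda$ is bounded. The two columns of $U_j$ then give the limits $(-i\zeta)^j/j!$ and $-i(-i\zeta)^j/j!$. These span all polynomials over $\mathbb R$. ∎

### 4.3. The critical window

**Lemma 4.3.** *For all small $\mu>0$ and each convergent with $q\ge2$, there are $\beta^-_\mu<\beta^+_\mu$ in $I$ with the following properties, uniformly in the convergent.*

(a) *For $\beta\in[\beta^-_\mu,\beta^+_\mu]$ and a Jordan quad $\Omega$, we have $\theta_{p/q}(\Omega^{Nq})\to\theta_*(\Omega)$ as $N\to\infty$ and $\mu N\to0$.*

(b) *Fix $\mu$ and a rectangle $\Omega$ parallel to the axes. As $N\to\infty$, the angle $\theta_{p/q}(\Omega^{Nq})$ tends to $\pi/2$ for $\beta\ge\beta^+_\mu$, and to $0$ for $\beta\le\beta^-_\mu$.*

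*Proof.* First take a sequence as in Lemma 4.2. Appendix A gives polynomials $f$ for which $\operatorname{Re}\int f^2$ satisfies the hypotheses of Corollary 2.4 on $\zeta(\Omega)$, with $\theta$ arbitrarily close to $\theta_*(\zeta(\Omega))$. That corollary and its dual yield
$$\theta(\Omega^{Nq})\to\theta_*(\zeta(\Omega)).$$
A square and its rotation by $\pi/2$ have the same lattice angle. This forces $a_\infty=1$.

Applied to a constant sequence, this shows that $m=0$ implies $a=1$. It also shows that $a\to1$ whenever $m\to0$ with $a\in[\frac12,2]$. So $a$ stays near $1$ along any path in $\mathcal P_q$ that starts at $m=0$ and on which $|m|\le\mu$, for small $\mu$. The convergence in (a) holds along all such paths.

In particular $m\ne0$ for all symmetric periodic couplings in $[\min J,\max J]$, both at $\beta_1$ and at $\beta_2$. These two connected sets contain homogeneous models with opposite signs of $m$. So the approximant has $m=0$ at some $\beta_0\in I$. Let $[\beta^-_\mu,\beta^+_\mu]$ be the component of $\{|m|\le\mu\}$ containing $\beta_0$. Then (a) holds. For small $\mu$ it follows that this interval is interior to $I$, so $|m|=\mu$ at its endpoints.

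Suppose that $m=-\mu$, and put $G=a/(2-2e^{2m})\asymp1/\mu$. By (4.2), on the cell of index $k$,
$$H_{\psi_++\psi_-}=2G-G\,(1+O(\mu))\,(e^{2\mu k_1}+e^{-2\mu k_1})+k_2+O(1).$$
Consider a rectangle of size of order $Nq$, centered at the origin and with horizontal ends. On the vertical axis this function is within $O(G+N)$ of its maximum. On the two sides it is below the maximum by at least $cGe^{c\mu N}-O(G+N)$. Lemma 2.3 shows that the angle tends to $\pi/2$. Symmetry covers the other rectangles.

If $m=\mu$, the dual argument gives the limit $0$. Comparison with $\beta_0$ shows that the first case occurs at $\beta^+_\mu$ and the second at $\beta^-_\mu$. Monotonicity in $\beta$ gives (b). ∎

## 5. The critical point and the scaling limit

### 5.1. The choice of the temperature

Let $\square$ be the unit square. By assumption (3), for every $N$ and all large $r$ there is a convergent with $N\le r/q\le CN$.

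**Lemma 5.1.** *For every rectangle $\Omega$ parallel to the axes and every $\varepsilon>0$ there are $K,r_1$ with the following property. If $\theta_\alpha(\square^r)\ge3\pi/8$ for some $\alpha$ and some $r\ge r_1$, then $\theta_{\alpha'}(\Omega^R)\ge\pi/2-\varepsilon$ for all $\alpha'$ and all $R\ge Kr$. Likewise, $\theta_\alpha(\square^r)\le\pi/8$ implies $\theta_{\alpha'}(\Omega^R)\le\varepsilon$.*

*Proof.* Take $\Omega_1\succ\square$ with $\theta_*(\Omega_1)<5\pi/16$. Fix a large $N$, then a small $\mu$, and choose $q$ as above. Lemma 3.3 gives $\theta_{p/q}(\Omega_1^r)\ge3\pi/8-o(1)$. By Lemma 4.3(a) and monotonicity, $\beta>\beta^+_\mu$.

For large $K$, Lemma 4.3(b) and Lemma 3.3 now give the conclusion for $Kr\le R\le K^2r$, both for $\Omega$ and for $\square$. Iteration covers all $R\ge Kr$. The second statement is proved in the same way. ∎

Let $r_0$ be the value of $r_1$ for $\square$ and $\varepsilon=\pi/16$. Define
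$$L(\beta)=\inf\{r\in\mathbb N,\ r\ge r_0:\ |\theta_\alpha(\square^r)-\pi/4|\ge\pi/8\text{ for some }\alpha\}.$$
By Lemma 5.1, the sets of $\beta\in I$ for which $\theta_\alpha(\square^r)$ tends to $\pi/2$, respectively to $0$, are open. They are disjoint and nonempty. Choose $\beta_c$ outside both. Then $L(\beta_c)=\infty$, and by continuity $L(\beta)\to\infty$ as $\beta\to\beta_c$. The uniqueness of $\beta_c$ will follow from (6.1).

By the *scaling regime* we mean $r\to\infty$ and $r/L(\beta)\to0$, with $\alpha$ and $\beta$ allowed to vary.

**Lemma 5.2.** *In the scaling regime, $\theta_\alpha(\Omega^r)\to\theta_*(\Omega)$ for every Jordan quad.*

*Proof.* Fix a large $N$, then a small $\mu$, and choose $q$ as before. Suppose that $\beta\notin[\beta^-_\mu,\beta^+_\mu]$ along a subsequence. Lemmas 4.3(b) and 3.3 then give $L(\beta)\le Kr$ for a fixed $K$, which is excluded. So Lemma 4.3(a) applies. Use it, with Lemma 3.3, for quads that approximate $\Omega$ from both sides. ∎

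This has two standard consequences, proved in Appendix B. They hold at all scales up to any fixed multiple of $L(\beta)$.

- **(P1)** An annulus of radii $r,2r$ contains an open circuit with probability at least $c$, under any boundary conditions. The same holds for dual circuits.
- **(P2)** The angle of a lattice quad tends to $0$, uniformly, as the extremal distance between its ends tends to infinity.

### 5.2. Rough domains

**Lemma 5.3.** (a) *There is $\gamma>0$ such that every solution on a disc $B_R$ with $R\le L(\beta)$ satisfies $\operatorname{osc}_{B_r}H_X\le C(r/R)^\gamma\operatorname{osc}_{B_R}H_X$ for $1\le r\le R$.*

(b) *Let quads $D_n$ of diameter $O(L(\beta))$ converge in the Carathéodory sense after rescaling by $r_n\to\infty$. Let $\Phi_n$ be the corresponding conformal maps from the unit disc. Let $Y$ be as in Lemma 2.1, with $\rho=1$. For $\varepsilon>0$, every point $w$ of the unit circle has a neighborhood $U$ with the following property. For large $n$, the values of $H_Y$ on $\Phi_n(U)$ are within $\varepsilon$ of the interval spanned by the levels of the one or two limiting arcs at $w$.*

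*Proof.* (a) Suppose that $0\le H_X\le1$ on $B_{Kr}$, and that its oscillation on $B_r$ exceeds $1-\delta$. By (2.5) and its dual, the annulus is crossed by a path with $H_X\ge1-C\delta$ and by a path with $H_X\le C\delta$. Cut the annulus along the second path. For small $\delta$, Lemma 2.3 shows that the resulting quad has angle at least $\pi/4$. For large $K$ this contradicts (P2). Iteration gives (a).

(b) Let $b$ be the larger of the levels at $w$. Approximate the curves $\Phi_n(\{|z-w|=K^{-j}\})$ by lattice crosscuts, for $j$ in a long fixed range. Let $M_j$ be the maximum of $(H_Y-b)^+$ in the region cut off by the $j$-th crosscut.

Suppose that $M_{j+1}>(1-\delta)M_j$. An ascending path then crosses the quad between the two crosscuts, with $H_Y-b\ge(1-C\delta)M_j$. On the sides of this quad $H_Y\le b$, except at primal vertices where $Y$ is closed. Lemma 2.3 again contradicts (P2). So $M_j$ decays geometrically. The lower bound is dual. ∎

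**Lemma 5.4.** *In the scaling regime, if uniformly bounded quads $D_n/r_n$ converge to $\Omega$ in the Carathéodory sense, then $\theta(D_n)\to\theta_*(\Omega)$.*

*Proof.* Suppose that $\theta(D_n)\to\theta>0$. Take $Y$ with $\rho=1$ and a small $\varphi<0$. Its levels are those of Corollary 2.4. Since $Y_3Y_4<0$, it changes sign at a primal vertex of $E_2$. Climbing from there gives a primal path to $E_1$ on which $H_Y\ge B$.

Let $\Omega'\Subset\Omega$ be the conformal image of a slightly smaller disc, with the marked points moved slightly into the sides. By Lemma 5.3(b), $H_Y$ satisfies the boundary inequalities of Corollary 2.4 on $\Omega'^{r_n}$. For the same reason, the path avoids the layers between the sides of $\Omega'^{r_n}$ and $\partial D_n$. It therefore crosses $\Omega'^{r_n}$ from end to end. By Lemma 5.3(a), replacing it there by a path of corners changes $H_Y$ by $o(1)$.

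Corollary 2.4 and Lemma 5.2 give $\theta\le\theta_*(\Omega)$. The reverse inequality is dual. ∎

### 5.3. Interfaces

**Lemma 5.5.** *In the scaling regime, the interface of Theorem 1.1(4) converges to $\mathrm{SLE}_{16/3}$, together with its driving function.*

*Proof.* We use [KS, Theorem 1.5 and Corollary 1.7]. Their hypothesis is that, after any stopping time, an unforced crossing of an annulus of large fixed modulus has probability less than $1/2$. Their conclusion is that the uniformized curves are tight, that limits are Loewner curves, and that the driving functions converge along with the curves. The hypothesis follows from (P1) and the domain Markov property, as in [KS, Section 4.1].

Take a subsequential limit in the half-plane, with free arc $(0,\infty)$, Loewner maps $g_t$ and driving function $W_t$. Stop when $t+|W_t|$ reaches a given value, and let $x$ be large.

Wire the arc $[x,x+\varepsilon]$ of the discrete domain separately. In the monotone coupling with the original measure, the two configurations agree outside the cluster of this arc. By (P2), the law of the stopped interface therefore changes in total variation by an amount that vanishes with $\varepsilon$.

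Under the new measure, the conditional probability that the two wired arcs are connected is a martingale. By Lemma 5.4 it converges to $\tan(\theta_t/2)$, where
$$\sin^2\theta_t=\frac{g_t(x+\varepsilon)-g_t(x)}{g_t(x+\varepsilon)-W_t}.$$
After division by $\sqrt\varepsilon$ this martingale remains bounded. Letting $\varepsilon\to0$, we find that
$$\Big(\frac{x\,g_t'(x)}{g_t(x)-W_t}\Big)^{1/2}=1+\frac{W_t}{2x}+\frac{3W_t^2-16t}{8x^2}+O(x^{-3})$$
is a martingale up to the stopping time. So $W_t$ and $W_t^2-\frac{16}3t$ are local martingales, and Lévy's theorem identifies $W$. ∎

## 6. Critical exponents

### 6.1. The correlation length

**Lemma 6.1.** *Lemma 5.3(a) holds for every $\gamma<1$.*

*Proof.* By iteration it suffices to prove the following. For each fixed large $K$, in the scaling regime,
$$\limsup\frac{\operatorname{osc}_{B_r}H_X}{\operatorname{osc}_{B_{2Kr}}H_X}\le \frac CK,$$
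with $C$ independent of $K$.

Normalize the denominator to $1$. By Lemma 5.3(a), a subsequence of $H_X(r\,\cdot)$ converges on $B_K$ to a continuous $h$. Add a constant so that $\max_{B_1}h=-\min_{B_1}h=b$, and suppose $b>0$. By the maximum principle, the annulus $B_K\setminus B_1$ is crossed by a path with $h>3b/4$ and by a path with $h<-3b/4$. They are separated by two disjoint crossings on which $|h|<b/4$.

These two crossings cut the annulus into two Jordan quads, with ends on the circles. Lemma 2.3, its dual and Lemma 5.2 show that both quads have $\theta_*\ge\Theta(b/2,1,b)\ge c\sqrt b$. In one of them the extremal distance between the ends is $\ell\ge\pi^{-1}\log K$. Since $\theta_*\le Ce^{-\pi\ell/2}$, we get $b\le C/K$. ∎

**Lemma 6.2.** *For every $\varepsilon>0$ and all large $r<L(\beta)$, we have $\partial_\beta\theta_\alpha(\square^r)\ge c_\varepsilon r^{1-\varepsilon}$.*

*Proof.* Let $\Psi=\Psi_{\square^r}$. As $\theta(\square^r)\in[\pi/8,3\pi/8]$, the rhombus $S(\partial\square^r)$ contains a disc of fixed radius.

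Apply Lemma 5.3(b) to the combinations of the two components of $\Psi$, on the boundary of a slightly smaller concentric square. Away from the marked points, $S$ is close to the appropriate vertex of the rhombus. Near a marked point, $S$ is close to the corresponding edge. Indeed, up to a small error, the quadratic form $Y\mapsto H_Y$ lies there between two forms whose difference has rank one.

So the image of the smaller square covers a disc of fixed radius. By (2.2), $\sum_e|\Psi|_e^2\Delta_e\ge c$, where the sum is over that square. There Lemma 6.1 gives $|\Psi|_e^2\le C_\varepsilon r^{\varepsilon-1}$. Hence $\sum_e\Delta_e\ge c_\varepsilon r^{1-\varepsilon}$. Now use (2.3) and $\partial_\beta\theta_e\ge c$. ∎

The length $L$ is monotone on each side of $\beta_c$. Integrating Lemma 6.2 gives $|\beta-\beta_c|\,r^{1-\varepsilon}\le C_\varepsilon$ for large $r<L(\beta)$. At $r=L(\beta)$ the angles at $\beta$ and $\beta_c$ differ by at least $\pi/8-o(1)$ for some phase. So (3.2) gives $|\beta-\beta_c|L(\beta)\ge c$. Thus
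$$L(\beta)=|\beta-\beta_c|^{-1+o(1)}.\tag{6.1}$$

### 6.2. The one-arm probability

Let $\pi(r,R)$ be the probability that $B_r$ is connected to the wired boundary of $B_R$.

**Lemma 6.3.** *$\pi(1,R)=R^{-1/8+o(1)}$ as $R\to\infty$, uniformly for $R\le L(\beta)$.*

*Proof.* By (P1), $\pi(r_1,r_3)\asymp\pi(r_1,r_2)\pi(r_2,r_3)$. Fix $0<\lambda_-<1/8<\lambda_+$. It suffices to show that, for each fixed $K$, in the scaling regime,
$$cK^{-\lambda_+}\le\pi(r,Kr)\le CK^{-\lambda_-},$$
with constants independent of $K$.

*The diffusion.* Parametrize $\mathrm{SLE}_{16/3}$ by the loss $t$ of logarithmic conformal radius at the origin. Let $Z_t$ be $\pi$ times the harmonic measure of the free arc. Itô's formula gives
$$dZ=\tfrac13\cot Z\,dt+\tfrac2{\sqrt3}\,dB.$$
It also shows that
$$e^{t/8}\cos^{1/2}(Z/2),\qquad e^{t/8}\sin^{1/2}(Z/2),\qquad e^{t/3}\sin^{1/2}Z$$
are local martingales.

Start at $Z_0=\delta$, and stop at the exit time $T$ from $(\delta/2,\pi-\delta')$, where $\delta'\le\delta$. Let $\mathcal L$ be the event of exit at the lower end. The third martingale gives $\mathbb Ee^{T/3}<\infty$, so optional stopping applies to the first two. It yields
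$$\mathbb Ee^{T/8}\le2,\qquad\mathbb E[e^{T/8};\mathcal L]=1+O(\delta).$$
The scale function is $\int\sin^{-1/2}$, so $Z$ reaches $\pi/2$ with probability at least $c\sqrt\delta$. Hence $\mathbb P(\mathcal L,\,T\ge1)\ge c\sqrt\delta$. For small $\delta$, uniformly in $\delta'$, we obtain
$$\mathbb E[e^{\lambda_-T};\mathcal L]\le1-c\sqrt\delta,\qquad\mathbb E[e^{\lambda_+T};\mathcal L]>1.\tag{6.2}$$
By Lemma 5.5 and compactness, the discrete exploration converges to this diffusion. The convergence is uniform over domains in $B_{Kr}$ with conformal radius at least $cr$.

*Lower bound.* Free a boundary arc so that $Z=\delta$, and explore until time $T$. On $\mathcal L$, enlarge the free arc until $Z=\delta$ again, and repeat. Freeing an arc can only lower the connection probability.

By (6.2), $\mathbb E[e^{\lambda_+T};\mathcal L,\,T_0^{-1}\le T\le T_0]\ge1$ for some $T_0$. By induction on $t$, successive lower exits accumulate a loss greater than $t$ with probability at least $e^{-\lambda_+(t+T_0)}$. Take $t=\log K$. At that moment the wired arc has harmonic measure at least $1/2$. By Beurling's estimate it comes within distance $Cr$ of the origin. This gives the lower bound.

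*Upper bound.* After each lower exit, wire the whole boundary. This can only raise the connection probability. In a wired domain we create a free arc as follows.

Let $\Phi$ map the unit disc onto the domain, fixing the origin, and put $z=\Phi(1-C_1\delta)$. Take an annulus around $z$ whose radii are small fixed multiples of the distance from $z$ to the boundary. Explore its innermost dual circuit, which by (P1) exists with probability at least $c$. If it exists, remove its interior. Otherwise remove the whole ball and wire its boundary. In both cases, join the hole to the outer boundary by a wired slit along the conformal radius.

By Koebe's theorem, one such attempt costs a loss $O(\delta)$. If $C_1$ is large, a successful attempt gives $Z\ge\delta$. We then wire part of the free arc to get $Z=\delta$. We repeat attempts until one succeeds, and then explore until time $T$. The total loss $T'$ of this cycle satisfies
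$$\mathbb E[e^{\lambda_-T'};\mathcal L]\le(1+C\delta)(1-c\sqrt\delta)<1,\qquad\mathbb Ee^{\lambda_-T'}\le C.$$
Summing over the number of cycles, the loss reaches $\log K-C$ before an upper exit with probability at most $C_\delta K^{-\lambda_-}$.

If an upper exit comes first, the wired arc has harmonic measure $\delta'/\pi$. By (P2) it is then connected to $B_r$ with a probability that vanishes with $\delta'$. Let $\delta'\to0$. ∎

### 6.3. Conclusion of the proof of Theorem 1.1

Item 4 is Lemmas 5.4 and 5.5 at $\beta_c$.

By (P1) and FKG, the critical correlation $\langle\sigma_x\sigma_y\rangle$ is comparable to the product of the one-arm probabilities at $x$ and $y$ up to distance $|x-y|/3$. Lemma 6.3 gives item 3.

For $\beta$ slightly above $\beta_c$, Appendix B shows that a box of size $CL(\beta)$ is connected to infinity with probability at least $1/2$. By (P1), $\langle\sigma_x\rangle$ is then comparable to the one-arm probability up to distance $L(\beta)$. Lemma 6.3 and (6.1) give the exponent in item 2.

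For $\beta$ slightly below $\beta_c$, Appendix B gives a decay rate at least $c/L(\beta)$. Chaining the circuits of (P1) at scale $L(\beta)$ gives a rate at most $C/L(\beta)$. With (6.1), this gives the exponent in item 1.

Monotonicity in $\beta$ extends the two positivity statements to all $\beta\ne\beta_c$. ∎

## Appendix A. The continuum comparison function

Mark the points $1,\ e^{2i\theta},\ -1,\ -e^{2i\theta}$ on the unit circle, with $E_1$ between the first two. Let $h$ be the bounded harmonic function with boundary values $0,\ A,\ B-\sin^2\varphi,\ B$, as in Corollary 2.4. Its jumps are the squares of the entries of (2.1), with alternating signs. Comparing residues gives
$$\partial_wh=\mathrm{const}\cdot\frac{(w+e^{-2i\varphi})^2}{(w^2-1)(w^2-e^{4i\theta})}.$$
So $h=\operatorname{Re}\int f^2$ with $f$ holomorphic. This property is conformally invariant.

The double zero lies on $E_2$. The inward derivative of $h$ is negative near the endpoints of $E_2$, hence nonpositive on all of $E_2$. In local half-plane coordinates at the zero, the leading term of $h-B$ is therefore $c(y^3-3x^2y)$ with $c>0$. So $h>B$ along the inward normal. By the maximum principle, every component of $\{h>B\}$ reaches $E_1$. Thus a path in $\{h>B\}$ joins the two ends.

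Given a Jordan quad, first shorten its ends slightly. Then transfer $h$ to a slightly larger Jordan domain containing its closure. By Radó's theorem the Riemann maps converge uniformly as the larger domain shrinks. So the inequalities of Corollary 2.4 hold strictly on the original quad. By Runge's theorem they persist for a polynomial $f$.

## Appendix B. Percolation estimates

*Proof of (P1).* Let $r$ be large and $r/L(\beta)$ small. Consider $[0,5r]\times[0,r/10]$ with wired short ends. By Lemma 5.2, its middle fifth is crossed horizontally with probability at least $c$. By the same lemma and comparison of boundary conditions, each extreme fifth has a vertical dual crossing with probability at least $c$, whatever happens elsewhere.

So with probability at least $c$ the middle is crossed by a path that is connected to neither end. Conditioning on the clusters of the ends shows that the middle is crossed with probability at least $c$ under free boundary conditions. FKG assembles such crossings into circuits, at scales up to a fixed multiple of $L(\beta)$. Bounded scales follow from finite energy. The dual statement has the same proof.

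*Proof of (P2).* Let $\ell$ be the extremal distance between the ends. Let $\Gamma$ be a curve joining the sides, of minimal diameter $d$. If a curve of diameter $Md$ joins the ends, the Euclidean metric on its $d$-neighborhood gives $\ell\le C(1+M)^2$.

Take a ball of radius $c\sqrt\ell\,d$ centered on $\Gamma$. The component of the quad in this ball that contains $\Gamma$ then misses one of the ends. An open path from that end to $\Gamma$ crosses an annulus of ratio $c\sqrt\ell$, within a part of the quad whose boundary is free. By (P1), this has probability at most $C\ell^{-c}$.

*Decay beyond $L(\beta)$.* Let $\beta>\beta_c$ be close to $\beta_c$, and let $\Lambda_R=[-R,R]^2$. By monotonicity, the bound (P1) for open circuits holds at all scales. Let $A$ be a decreasing event in $\Lambda_R$. Conditioning on the outermost open circuit in $\Lambda_{2R}\setminus\Lambda_R$ gives
$$c\,\mathbb P^{\rm free}_{\Lambda_{2R}}(A)\le\mathbb P^{\rm free}_{\Lambda_{2R}}(A,\text{ an open circuit exists})\le\mathbb P^{\rm wired}_{\Lambda_{2R}}(A).$$

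Let $A$ be a dual crossing, in the short direction, of one of the four rectangles covering $\Lambda_R\setminus\Lambda_{R/2}$. Extend that rectangle lengthwise to $\partial\Lambda_{2R}$. By Lemma 5.1, the right side above is arbitrarily small when $R=KL(\beta)$ and $K$ is large. So a dual crossing of the annulus is unlikely under all boundary conditions on $\Lambda_{2R}$.

A Peierls argument now bounds the probability of a dual path from $\Lambda_R$ to distance $nR$ by $Ce^{-cn}$. In particular, a box of size $CL(\beta)$ is connected to infinity with probability at least $1/2$. For $\beta<\beta_c$, the dual argument gives the same decay for open paths.
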